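\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\nn}{{\bf n}}
\newcommand{\RR}{{\bf R}}
\newcommand{\e}{{\rm e}}
\newcommand{\cL}{{\mathcal L}}

\title{Harnack inequalities for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The gradient estimate for nonnegative Ricci curvature gives a Harnack inequality and a Liouville theorem. We prove both for noncollapsed three-manifolds with nonnegative scalar curvature, one end and first Betti number zero. Distance is measured by the reciprocal $b$ of the Green's function, and noncollapsed means that $\{b<r\}$ has volume at most a constant times $r^3$. The Harnack inequality needs this at only one point and one scale. It follows that the harmonic functions of a fixed polynomial growth form a finite dimensional space and, given a Sobolev inequality, that volume doubling, a Poincar\'e inequality and a heat kernel lower bound hold. The power three is sharp: there is a complete metric on $\RR^3$ with nonnegative scalar curvature, volume growth $r^{3+o(1)}$ and a nonconstant bounded harmonic function.
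\end{abstract}

\maketitle

\section{Introduction}

When $\Ric\geq0$, harmonic functions behave much as they do on Euclidean space. Positive ones satisfy a scale-invariant Harnack inequality and are constant if they are entire, \cite{Y,ChY}, and those of a fixed polynomial growth form a finite dimensional space, \cite{CM1}. The proofs rest on the Bochner formula and volume comparison, both of which need a Ricci bound. We will show that in dimension three the conclusions survive when only the scalar curvature $S$ is nonnegative, as long as the manifold does not collapse.

Throughout, $M^3$ is complete, connected and open, and has a positive Green's function $G$ with $\Delta G(p,\cdot)=-4\pi\,\delta_p$ that tends to zero at infinity. Set
\begin{align}
 b(x,y)=\frac{1}{G(x,y)}\quad\text{and}\quad D_r(p)=\{x \mid b(p,x)<r\}\,.
\end{align}
When $p$ is fixed, we write $u=G(p,\cdot)$, $b=1/u$ and $D_r=D_r(p)$. On $\RR^3$, $b$ is the distance and $D_r$ is a ball.

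Colding and Minicozzi, \cite{CM3}, proved the sharp average gradient estimate
\begin{align}
 r^{-2}\int_{b=r}|\nabla b|^2\leq4\pi
\end{align}
when $M$ has first Betti number zero, one end, $S\geq0$ and $|\nabla u|\to0$ at infinity. By Jensen's inequality, this gives $\Vol(D_r)\geq\frac43\pi r^3$. Our noncollapsing condition is the reverse inequality, up to a constant.\footnote{If $\Ric\geq0$ and the asymptotic volume ratio is $\vartheta$, then $r^{-3}\Vol(D_r)\to\frac43\pi\,\vartheta^{-2}$. So in that case the condition at large scales is Euclidean volume growth.}

\begin{Thm}\label{t:harnack}
Given $\Lambda$, there exists $C=C(\Lambda)$ with the following property. If $M^3$ has first Betti number zero, one end and $S\geq0$, and $\Vol(D_r)\leq\Lambda r^3$ for some $r$, then every positive harmonic function $h$ on $D_{Cr}$ satisfies
\begin{align}
 \sup_{D_{r/C}}h\leq C\inf_{D_{r/C}}h\,.
\end{align}
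\end{Thm}

There is no assumption on the Ricci curvature, the injectivity radius, or the geometry at other points or scales. The theorem gives scalar curvature versions of Yau's Liouville theorem and of the finite dimensionality in \cite{CM1}.

\begin{Cor}\label{c:liouville}
Suppose that $M^3$ has first Betti number zero, one end and $S\geq0$.
\begin{enumerate}
\item If $\liminf_{r\to\infty}r^{-3}\Vol(D_r)<\infty$, then every positive harmonic function on $M$ is constant.
\item If $\Vol(D_r)\leq\Lambda r^3$ for all large $r$, then for each $d\geq0$ the space of harmonic functions with $h=O(b^d)$ at infinity has dimension at most $C(\Lambda)^{d+1}$.
\end{enumerate}
\end{Cor}

We do not obtain the Euclidean order $d^2$ in (2). On the other hand, the power of $r$ in the hypothesis cannot be raised. This is a real difference from Ricci curvature, where the Liouville theorem needs no volume assumption.

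\begin{Thm}\label{t:example}
There is a complete metric on $\RR^3$ with $S\geq0$ that has a nonconstant bounded harmonic function, while its Green's function tends to zero at infinity and $\Vol(D_r)=O(r^{3+\epsilon})$ as $r\to\infty$ for every $\epsilon>0$.
\end{Thm}

The Liouville theorem also fails with two ends, as the Schwarzschild metric shows. It fails in dimension four as well: the product of the hyperbolic plane and a small two-sphere is simply connected, has one end and $S>0$, and satisfies the Euclidean Sobolev inequality, but it has many bounded harmonic functions.

Theorem \ref{t:harnack} comes from the following pointwise estimate for the Green's function.

\begin{Pro}\label{p:green}
Under the hypotheses of Theorem \ref{t:harnack}, there exists $C=C(\Lambda)$ so that if $b(x)\leq r/C$ and $b(y)\geq Cr$, then
\begin{align}
 C^{-1}\,G(p,y)\leq G(x,y)\leq C\,G(p,y)\,.
\end{align}
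\end{Pro}

To prove this, we build a conformal factor out of the three Green's functions with poles $p$, $x$ and $y$, and take a stable minimal sphere around $p$ in the new metric. Stability gives an average gradient estimate on this sphere for all three functions at once. The flux of $u$ through the sphere is $4\pi$, and we show that this keeps the sphere from being long and thin. The Trudinger inequality on the sphere then turns the gradient estimate into bounds for the functions, and Green's identity carries the bounds to the poles.

\vskip1mm
A Sobolev inequality gives noncollapsing at every point and every scale. We then get the basic tools of analysis for Ricci curvature (cf. \cite{LY,SC}), with $b$ in place of the distance.

\begin{Thm}\label{t:sobolev}
Suppose that $M^3$ has first Betti number zero, one end and $S\geq0$, and that $\|\zeta\|_{L^6}^2\leq C_S\int|\nabla\zeta|^2$ for all compactly supported $\zeta$.\footnote{The existence and decay of $G$ are automatic in this case; see Appendix \ref{s:app}.} There are $c,C,\alpha>0$, depending only on $C_S$, so that the following hold at all points and scales.
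\begin{enumerate}
\item $b(x,y)\leq C\,(b(x,z)+b(z,y))$ and $c\,r^3\leq\Vol(D_r)\leq C\,r^3$.
\item If $h$ is harmonic on $D_r$ and $s<r$, then $\osc_{D_s}h\leq C\,(s/r)^\alpha\osc_{D_r}h$.
\item If $F$ is smooth and $\bar F$ is its mean on $D_{cr}$, then $\int_{D_{cr}}|F-\bar F|^2\leq C\,r^2\int_{D_r}|\nabla F|^2$.
\item If $b(x,y)\leq c\sqrt t$, then the heat kernel satisfies $c\,t^{-3/2}\leq H(x,y,t)\leq C\,t^{-3/2}$.
\end{enumerate}
\end{Thm}

By (1) and \cite{MS}, a fixed power of $b$ is uniformly comparable to a metric, and these metrics are uniformly doubling. With these metrics, the manifolds with a given $C_S$ are therefore precompact in the pointed measured Gromov--Hausdorff topology. The Riemannian distance is badly behaved under a scalar curvature bound, as the examples of Lee--Naber--Neumayer, \cite{LNN}, and Kazaras--Xu, \cite{KX}, show. A regularity theory was developed in \cite{LNN} in all dimensions when the entropy is almost Euclidean. No smallness is assumed here.

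\vskip2mm
The use of $b$ in monotonicity formulas goes back to Colding, \cite{C}. Level sets of harmonic functions were applied to scalar curvature in \cite{St,MW1,AMO,CM3}; see \cite{CF} for manifolds with boundary and \cite{YZ,YoZ} for consequences in topology. The closest Liouville theorem that we know is due to Munteanu--Wang, \cite{MW2}. They show that a three-manifold with $S\geq1$, finitely many ends and finite first Betti number has no positive Green's function at all. We know of no earlier Liouville theorem or Harnack inequality for $S\geq0$ in the generality above.

Several of our tools come from elsewhere. The stability inequality is used as in Schoen--Yau, \cite{SY}. Conformal changes by a power of a Green's function were combined with Gromov's $\mu$-bubbles, \cite{G}, by Chodosh--Li, \cite{ChL2}, and J. Zhu, \cite{Z}, used $\mu$-bubbles to find minimal surfaces in open manifolds. Testing stability with functions of the distance is a method of \cite{P,CM2,Ca}, and K. Xu, \cite{X}, proved isoperimetric inequalities for stable surfaces in terms of their area and diameter. The passage from a gradient bound for the logarithm to a Harnack inequality follows the pattern of Moser, \cite{Mo}.

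\section{The isoperimetric inequality on a stable sphere}\label{s:sphere}

In this section, $\Sigma$ is a two-sphere with a smooth metric, $K$ is its curvature, $|E|$ is the area of a subset $E$, and $Q\geq0$ is a continuous function. We consider the stability inequality
\begin{align}\label{e:stab}
 \int_\Sigma Q\,\zeta^2\leq\int_\Sigma\left(|\nabla\zeta|^2+K\,\zeta^2\right).
\end{align}
Taking $\zeta=1$ gives $\int Q\leq4\pi$. A long thin sphere can satisfy \eqref{e:stab}, but then $\int\sqrt Q$ is small compared to $|\Sigma|^{1/2}$. This is the idea behind the next proposition.

\begin{Pro}\label{p:iso}
If \eqref{e:stab} holds for all $\zeta$, $|\Sigma|\leq A$ and $\int\sqrt Q\geq a>0$, then there exists $c=c(A,a)>0$ so that every smooth domain $E\subset\Sigma$ has
\begin{align}\label{e:iso}
 \operatorname{Length}(\partial E)^2\geq c\,\min\{|E|,|\Sigma\setminus E|\}\,.
\end{align}
\end{Pro}

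\subsection{The distance to a curve}

Let $\gamma\subset\Sigma$ be a smooth simple closed curve of length $L$. Let $E_\pm$ be the two disks that it bounds and $d$ the distance to $\gamma$. Given $0<a_\pm\leq\max_{E_\pm}d$, set $\theta=(1-d/a_\pm)_+$ on $E_\pm$.

\begin{Lem}\label{l:curve}
If \eqref{e:stab} holds for the functions that vanish where $\theta$ does, then
\begin{align}\label{e:curve}
 \frac3{16}\sum_\pm a_\pm^{-2}\int_{E_\pm\cap\{\theta>0\}}\theta^{-1/2}+\int_\Sigma Q\,\theta^{3/2}\leq\frac32\,L\left(\frac1{a_+}+\frac1{a_-}\right).
\end{align}
\end{Lem}

\begin{proof}
Work on one of the disks $E$ and drop the subscript. Let $\kappa$ be the total geodesic curvature of $\gamma$ as the boundary of $E$, and let $\ell(s)$ be the length of $E\cap\{d=s\}$. For almost every $s<a$, the set $T_s=E\cap\{d\leq s\}$ is a connected planar surface with at least two boundary components. Thus $\chi(T_s)\leq0$, and \eqref{e:hartman} gives
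\begin{align}
 \ell'(s)\leq-\kappa-\int_{T_s}K
\end{align}
as measures on $(0,a)$. In particular, $\ell$ is bounded. Set $F(s)=(1-s/a)^{3/2}$. Since $F'\leq0$ and $F(a)=F'(a)=0$, we get
\begin{align}
 \int_EK\,\theta^{3/2}&=-\int_0^aF'(s)\int_{T_s}K\leq-\kappa-F'(0)\,L-\int_0^aF''\,\ell\notag\\
 &=-\kappa+\frac{3L}{2a}-\frac3{4a^2}\int_{E\cap\{\theta>0\}}\theta^{-1/2}\,.
\end{align}
The function $\zeta=\theta^{3/4}$ has $|\nabla\zeta|^2=\frac9{16}\,a^{-2}\,\theta^{-1/2}$ where $\theta>0$, and this is integrable since $\ell$ is bounded. Use $\zeta$ in \eqref{e:stab} and add the two sides. The terms $\kappa_\pm$ cancel, giving \eqref{e:curve}.
\end{proof}

The next lemma provides short curves to use in \eqref{e:curve}.

\begin{Lem}\label{l:short}
Let $d_0$ be the distance to $x_0\in\Sigma$. If $\max d_0\geq3s$, then there is a curve $\gamma\subset\{s<d_0<2s\}$ as above with $\max_{E_\pm}d\geq s$ and
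\begin{align}
 L\leq4\,s^{-1}\,|\{s<d_0<2s\}|\,.
\end{align}
\end{Lem}

\begin{proof}
Choose a smooth function within $s/4$ of $d_0$ whose gradient has norm at most two. By the coarea formula, it has a regular value in $(5s/4,7s/4)$ whose level set satisfies the length bound. Some component of this level set separates $x_0$ from a maximum point of $d_0$. Both points are at distance at least $s$ from it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:iso}]
We first bound the diameter $R$ of $\Sigma$. Lemma \ref{l:short} with $s=R/3$ gives a curve with $L\leq12A/R$ and $a_\pm=\max_{E_\pm}d\in[R/3,R]$. For this choice, $\theta>0$ almost everywhere, and \eqref{e:curve} gives
\begin{align}
 \int\theta^{-1/2}\leq CA\quad\text{and}\quad\int Q\,\theta^{3/2}\leq CA\,R^{-2}\,.
\end{align}
By H\"older's inequality,
\begin{align}
 a\leq\int\sqrt Q\leq\left(\int Q\,\theta^{3/2}\right)^{\frac16}\left(\int Q\right)^{\frac13}\left(\int\theta^{-1/2}\right)^{\frac12}\leq C\,A^{2/3}\,R^{-1/3}\,.
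\end{align}
Thus $R\leq CA^2a^{-3}$. The Cauchy--Schwarz inequality also gives $|\Sigma|\geq a^2/(4\pi)$.

Now let $\gamma$ be any simple closed curve and again take $a_\pm=\max_{E_\pm}d\leq R$. Since $\theta\leq1$, \eqref{e:curve} gives
\begin{align}
 \frac38\,\frac{\sqrt{|E_+|\,|E_-|}}{a_+a_-}\leq\frac3{16}\left(\frac{|E_+|}{a_+^2}+\frac{|E_-|}{a_-^2}\right)\leq\frac{3LR}{a_+a_-}\,.
\end{align}
The larger disk has area at least $|\Sigma|/2$, so this is \eqref{e:iso} for disks.

For a general $E$, let $E_i$ be the smaller disk bounded by the $i$-th component of $\partial E$. The function $1_E+\sum1_{E_i}$ is constant modulo two almost everywhere. Hence the $E_i$ cover either $E$ or its complement, and \eqref{e:iso} follows by adding the inequalities for the $E_i$.
\end{proof}

\subsection{The Sobolev and Trudinger inequalities}

We will use Proposition \ref{p:iso} through two standard consequences.

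\begin{Cor}\label{c:trud}
Under the hypotheses of Proposition \ref{p:iso}, if $\xi$ is smooth and nonconstant and $m$ is a median of $\xi$, then
\begin{align}
 \|\xi-m\|_{L^4}&\leq C(A,a)\,\|\nabla\xi\|_{L^{4/3}}\,,\label{e:sob}\\
 |\{|\xi-m|>t\}|&\leq|\Sigma|\,\exp\left(-c\,t^2\,\|\nabla\xi\|_{L^2}^{-2}\right).\label{e:trud}
\end{align}
\end{Cor}

\begin{proof}
By \eqref{e:iso} and the coarea formula, $\|\eta\|_{L^2}\leq C\|\nabla\eta\|_{L^1}$ whenever $|\{\eta\ne0\}|\leq|\Sigma|/2$. Taking $\eta=(\xi-m)_\pm^2$ and using H\"older's inequality gives \eqref{e:sob}.

Next, let $V(t)=|\{\xi>m+t\}|$. By \eqref{e:iso} and Cauchy--Schwarz, $c\,V\leq-V'\int_{\xi=m+t}|\nabla\xi|$ for almost every $t>0$. Dividing by $V$, taking square roots and integrating gives
\begin{align}
 c\,t^2\leq\|\nabla\xi\|_{L^2}^2\,\log\frac{V(0)}{V(t)}
\end{align}
as long as $V(t)>0$. The same holds for $-\xi$, and \eqref{e:trud} follows.
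\end{proof}

\section{A minimal sphere adapted to superharmonic functions}

In this section, $M^3$ has first Betti number zero, one end and $S\geq0$, and the pole $p$ is fixed. We will work at scale one. A smooth positive superharmonic function $v$ on $M$ is {\emph{admissible}} if
\begin{align}
 \int_{b=s}v\,|\nab1 u|\leq8\pi\quad\text{for all regular values }s\in(1/2,1)\,.
\end{align}
Fix two admissible functions $v$ and $w$ and define
\begin{align}
 f&=\log\left(4+\log(1+1/v)\right),\\
 \phi&=1+u^{3/4}+v^{1/8}+w^{1/8}+\e^{-f}\,.
\end{align}
The function $\phi$ will be the conformal factor. The power of $u$ is above $\frac12$ so that $p$ becomes an expanding end, while the powers of $v$ and $w$ are small enough that we can find a competitor of bounded area. The function $f$ detects where $v$ is small. We will see that $\phi$ is superharmonic, so we can set
\begin{align}
 q=\left(-\Delta\phi/\phi\right)^{1/2}\,.
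\end{align}

\begin{Pro}\label{p:sphere}
If $\Vol(D_1)\leq\Lambda$, then there is a bounded domain $\Omega\ni p$ with smooth boundary $\Sigma$ so that the following hold.
\begin{enumerate}
\item[(A)] $\int_\Sigma q^2\leq4\pi$ and $\int_\Sigma\phi^k\leq C(k,\Lambda)$ for every $k\geq0$.
\item[(B)] If $\tau>0$ and $\Sigma\cap\{v>\tau\}$ has area at least $\tau$, then $\int_\Sigma f^4\leq C(\tau,\Lambda)$.
\end{enumerate}
\end{Pro}

The constants do not depend on $v$ or $w$. Integrals and gradients are taken in the original metric $g$ unless they carry a hat.

\subsection{The conformal factor}

The next lemma says that $q$ controls all of the gradients that we need.

\begin{Lem}\label{l:grad}
The function $f$ is subharmonic, $\phi$ is superharmonic on $M\setminus\{p\}$, and there is a universal $C$ so that
\begin{align}
 |\nabla u|&\leq C\,u^{5/8}\,\phi^{1/2}\,q\leq C\,\phi^{4/3}\,q\,,\label{e:gu}\\
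 |\nabla v|&\leq C\,v^{15/16}\,\phi^{1/2}\,q\leq C\,\phi^8\,q\,,\qquad|\nabla w|\leq C\,\phi^8\,q\,,\label{e:gv}\\
 |\nabla f|&\leq C\,\phi^{1/2}\,q\,,\qquad|\nabla\log\phi|\leq C\,q\,.\label{e:gf}
\end{align}
\end{Lem}

\begin{proof}
Write $\e^f=\lambda(v)$, where $\lambda(t)=4+\log(1+1/t)$. Since $\lambda'<0$ and $\lambda''\geq(\lambda')^2$, we have $\Delta\e^f\geq|\nabla\e^f|^2$. This gives $\Delta f\geq(\e^f-1)\,|\nabla f|^2\geq0$ and, since $\e^f\geq4$,
\begin{align}
 -\Delta\e^{-f}=\e^{-f}\left(\Delta f-|\nabla f|^2\right)\geq\tfrac12\,|\nabla f|^2\,.
\end{align}
If $z>0$ is superharmonic and $0<a<1$, then $-\Delta z^a\geq a(1-a)\,z^a\,|\nabla\log z|^2$. Adding these inequalities, we get
\begin{align}
 C\,\phi\,q^2\geq u^{3/4}\,|\nabla\log u|^2+v^{1/8}\,|\nabla\log v|^2+w^{1/8}\,|\nabla\log w|^2+|\nabla f|^2\,.
\end{align}
The claims follow from this, since $u\leq\phi^{4/3}$ and $v,w\leq\phi^8$.
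\end{proof}

Define $\hat g=\phi^4\,g$ on $M\setminus\{p\}$ and set $Q=\phi^{-4}\,q^2$. The scalar curvature of $\hat g$ is
\begin{align}\label{e:Shat}
 \hat S=\phi^{-5}\,(S\,\phi-8\,\Delta\phi)\geq8\,Q\,.
\end{align}
On a surface, the area forms are related by $d\hat A=\phi^4\,dA$. Therefore
\begin{align}\label{e:dict}
 Q\,d\hat A=q^2\,dA\quad\text{and}\quad\sqrt Q\,d\hat A=\phi^2\,q\,dA\,.
\end{align}
If $\Sigma$ bounds a bounded domain containing $p$, then the flux of $u$ through $\Sigma$ is $4\pi$. Thus \eqref{e:gu} gives
\begin{align}\label{e:flux}
 4\pi\leq C\int_\Sigma u^{5/8}\,\phi^{1/2}\,q\leq C\int_\Sigma\phi^{4/3}\,q\leq C\int_\Sigma\sqrt Q\,d\hat A\,.
\end{align}

\subsection{Finding the sphere}

We now construct a stable minimal sphere around $p$. The only difficulty is to keep a minimizing surface from running off to infinity.

\begin{Lem}\label{l:exist}
There is a bounded domain $\Omega\ni p$ whose boundary $\Sigma$ is a smooth two-sphere so that $(\Sigma,\hat g)$ satisfies \eqref{e:stab} with $Q=\phi^{-4}q^2$ and
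\begin{align}\label{e:area}
 c_0\leq\hat A(\Sigma)\leq C_0\,\Vol(D_1)^{1/2}\,,
\end{align}
where $c_0,C_0>0$ are universal.
\end{Lem}

\begin{proof}
{\emph{A competitor.}} On $U=\{1/2<b<1\}$, we have $\phi^8\leq C(1+v+w)$ and $|\nabla b|\leq|\nabla u|$. The coarea formula and admissibility give $\int_U\phi^8\,|\nabla b|^2\leq C$. Therefore,
\begin{align}
 \int_{1/2}^1\hat A(\{b=s\})\,ds=\int_U\phi^4\,|\nabla b|\leq C\,\Vol(D_1)^{1/2}\,.
\end{align}
Fix a regular value $s_0\in(1/2,1)$ with $A_0:=\hat A(\{b=s_0\})\leq C_0\Vol(D_1)^{1/2}$.

{\emph{Approximate minimizers.}} Since $u$ is asymptotic to the inverse distance at $p$ to first order, the $\hat g$-mean curvature of a small geodesic sphere $\partial B_\delta(p)$, with respect to the outward normal $\nn$, is
\begin{align}
 \phi^{-2}\left(\frac{2+o(1)}\delta+4\,\partial_\nn\log\phi\right)=\phi^{-2}\,\frac{-1+o(1)}\delta<0\,.
\end{align}
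Fix such a $\delta$ with $\overline{B_\delta(p)}\subset D_{s_0}$. For each small $\epsilon>0$, choose a bounded smooth domain $U_\epsilon\supset B_{1/\epsilon}(p)$ and a smooth $\mu\geq0$ on $U_\epsilon$ that vanishes on $B_{1/\epsilon}(p)$, tends to infinity at $\partial U_\epsilon$, and satisfies
\begin{align}
 |\hat\nabla\mu|\leq|\nabla\mu|\leq\tfrac12\,\mu^2+\epsilon\,.
\end{align}
This is possible since $M$ is complete: take $\mu$ to be a function of a smoothing of the distance to $p$. Now minimize
\begin{align}
 \hat A(\partial E)+\int_E\mu\,d\hat V
\end{align}
over the sets of finite perimeter with $B_\delta(p)\subset E\Subset U_\epsilon$. Both boundaries are strict barriers, so there is a minimizer whose boundary is smooth and touches neither of them; see \cite{G,Z,ChL1}. Comparing with $D_{s_0}$ gives $\hat A(\partial E)\leq A_0$.

Let $\Omega$ be the component of $E$ containing $p$, together with the bounded components of its complement. Since $M$ has one end, both $\Omega$ and its complement are connected. If $\Sigma=\partial\Omega$ were disconnected, then some loop would cross one of its components exactly once, contradicting that the first Betti number is zero. Thus $\Sigma$ is a single component of $\partial E$.

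The mean curvature of $\Sigma$ is $-\mu$. The second variation formula and the Gauss equation give
\begin{align}\label{e:second}
 \int_\Sigma\left(|\hat\nabla\zeta|^2+\hat K\,\zeta^2\right)d\hat A\geq\int_\Sigma\left(\tfrac12\,\hat S+\tfrac34\,\mu^2-|\hat\nabla\mu|\right)\zeta^2\,d\hat A\,.
\end{align}
By \eqref{e:Shat}, the coefficient on the right is at least $Q-\epsilon$ everywhere, and at least $Q$ on $B_{1/\epsilon}(p)$.

{\emph{The surface stays in a compact set.}} Taking $\zeta=1$ gives $\int Q\,d\hat A\leq2\pi\chi(\Sigma)+\epsilon A_0$, while \eqref{e:flux} gives $\int Q\,d\hat A\geq c/A_0$. For small $\epsilon$, it follows that $\chi(\Sigma)>0$. Since $\Sigma$ is a connected boundary, it is a sphere and $\int Q\,d\hat A\leq5\pi$. The first inequality in \eqref{e:flux} now gives
\begin{align}
 4\pi\leq C\,(5\pi A_0)^{1/2}\,\max_\Sigma u^{5/8}\,.
\end{align}
Hence $\Sigma$ contains a point $x_0$ in a compact subset of $M\setminus\{p\}$ that does not depend on $\epsilon$. Let $d_0$ be the intrinsic distance to $x_0$ on $(\Sigma,\hat g)$. Near $x_0$, the surface is stable and minimal, so the curvature estimate of \cite{S} gives $\hat A(\{d_0\leq1\})\geq a_0$, where $a_0>0$ does not depend on $\epsilon$.

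Fix an integer $J$ and take $\epsilon$ so small that $\{d_0\leq6\cdot2^J\}\subset B_{1/\epsilon}(p)$. Suppose that $\max d_0\geq3\cdot2^J$. For each $s=1,2,4,\dots,2^J$, let $\gamma$ be given by Lemma \ref{l:short} and let $E_-$ be the side containing $x_0$. Apply Lemma \ref{l:curve} with $a_+=s$ and $a_-=\min\{3s,\max_{E_-}d\}$. Then $\theta$ is supported in $\{d_0\leq5s\}$, where \eqref{e:stab} holds, and $\theta>0$ almost everywhere on $\{d_0\leq1\}$. Thus \eqref{e:curve} gives $L\geq c\,a_0/s$ and, consequently,
\begin{align}
 \hat A(\{s<d_0<2s\})\geq c\,a_0/4\,.
\end{align}
These annuli are disjoint, so $J\leq CA_0/a_0$. If we fix $J$ larger than this, then $\max d_0<3\cdot2^J$ for all small $\epsilon$. For such an $\epsilon$, the sphere $\Sigma$ lies in $B_{1/\epsilon}(p)$ and \eqref{e:stab} holds for all $\zeta$. Finally, the lower bound in \eqref{e:area} follows from \eqref{e:flux} and $\int Q\,d\hat A\leq4\pi$.
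\end{proof}

The constant function one is admissible. Taking $v=w=1$ and scaling, \eqref{e:area} gives
\begin{align}\label{e:lowervol}
 \Vol(D_r)\geq c\,r^3\quad\text{for all }r>0\,,
\end{align}
with a universal $c>0$ and with no assumption on $|\nabla u|$.

\subsection{Estimates on the sphere}

We can now apply the results of Section \ref{s:sphere}.

\begin{proof}[Proof of Proposition \ref{p:sphere}]
Let $\Sigma$ be given by Lemma \ref{l:exist}. By \eqref{e:dict}, we have $\int_\Sigma q^2\leq4\pi$. By \eqref{e:flux} and \eqref{e:area}, Corollary \ref{c:trud} applies on $(\Sigma,\hat g)$ with constants that depend only on $\Lambda$.

The Dirichlet energy is conformally invariant on a surface, so \eqref{e:gf} bounds the energy of $\log\phi$ on $(\Sigma,\hat g)$. If $m$ is a median of $\log\phi$, then \eqref{e:trud} gives
\begin{align}\label{e:moments}
 \int_\Sigma\phi^k\,d\hat A\leq C(k,\Lambda)\,\e^{km}\quad\text{for every }k\in\RR\,.
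\end{align}
To bound $m$, we use the flux once more. By \eqref{e:flux} and \eqref{e:moments},
\begin{align}
 4\pi\leq C\int_\Sigma\phi^{4/3}\,q\leq C\left(\int_\Sigma\phi^{-4/3}\,d\hat A\right)^{1/2}\leq C(\Lambda)\,\e^{-2m/3}\,.
\end{align}
Thus $m\leq C(\Lambda)$, and (A) follows since $dA\leq d\hat A$.

Next, \eqref{e:gf} gives $|\hat\nabla f|\leq C\,\phi^{1/2}\sqrt Q$. By H\"older's inequality and \eqref{e:moments}, the $L^{4/3}$ norm of $\hat\nabla f$ on $(\Sigma,\hat g)$ is at most $C(\Lambda)$. If $m_f$ is a median of $f$, then \eqref{e:sob} gives
\begin{align}
 \int_\Sigma|f-m_f|^4\,d\hat A\leq C(\Lambda)\,.
\end{align}
In case (B), we have $0<f\leq C(\tau)$ on a set of $\hat g$-area at least $\tau$. This bounds $m_f$ and gives (B).
\end{proof}

\section{The main theorems}

In this section, we will first prove the estimate for the Green's function and then deduce the other positive results from it.

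\subsection{The estimate for the Green's function}

We apply Proposition \ref{p:sphere} to smoothings of $G(x,\cdot)$ and $G(y,\cdot)$. There is no a priori control on where $\Sigma$ lies, so part of the proof is to show that it separates $x$ from $y$.

\begin{proof}[Proof of Proposition \ref{p:green}]
After scaling, we can assume that $r=1$ and that $p,x,y$ are distinct. All constants will depend only on $\Lambda$. Let $\nu_x$ and $\nu_y$ be smooth probability measures supported near $x$ and $y$. Choose the supports so small that
\begin{align}\label{e:close}
 \frac{G(x',y')}{G(x,y)}\,,\quad\frac{u(x')}{u(x)}\,,\quad\frac{u(y')}{u(y)}\quad\text{all lie in }[0.9,1.1]
\end{align}
for $x'$ and $y'$ in the respective supports. Set $\beta=\int u\,d\nu_y$ and
\begin{align}
 w=\int G(\cdot,x')\,d\nu_x(x')\,,\qquad v=\beta^{-1}\int G(\cdot,y')\,d\nu_y(y')\,.
\end{align}
Then $\beta$ is comparable to $G(p,y)$, $v(p)=1$, $-\Delta w=4\pi\nu_x$ and $-\Delta v=4\pi\beta^{-1}\nu_y$. By \eqref{e:mean}, both $v$ and $w$ are admissible. Let $\Omega$ and $\Sigma$ be given by Proposition \ref{p:sphere}. By (A) and Lemma \ref{l:grad},
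\begin{align}\label{e:bdry}
 \int_\Sigma(1+u+v+w)\,\left(|\nabla u|+|\nabla v|+|\nabla w|\right)\leq C\int_\Sigma\phi^{16}\,q\leq C\,.
\end{align}

{\emph{The position of the poles.}} The divergence theorem and Green's identity on $\Omega$ give
\begin{align}
 4\pi\,\beta^{-1}\,\nu_y(\Omega)&=-\int_\Sigma\partial_\nn v\leq C\,,\\
 4\pi\int_{M\setminus\Omega}u\,d\nu_x&=4\pi\left(w(p)-\int_\Omega u\,d\nu_x\right)=\int_\Sigma\left(u\,\partial_\nn w-w\,\partial_\nn u\right)\leq C\,.
\end{align}
Thus $\nu_y(\Omega)\leq C/b(y)$ and $\nu_x(M\setminus\Omega)\leq C\,b(x)$. If $b(x)$ is small enough and $b(y)$ is large enough, depending on $\Lambda$, then
\begin{align}\label{e:sep}
 \nu_x(\Omega)\geq\tfrac34\quad\text{and}\quad\nu_y(\Omega)\leq\tfrac14\,.
\end{align}

{\emph{The upper bound.}} Green's identity for $v$ and $w$, together with \eqref{e:close} and \eqref{e:sep}, gives
\begin{align}
 C\geq\frac1{4\pi}\int_\Sigma\left(w\,\partial_\nn v-v\,\partial_\nn w\right)=\int_\Omega v\,d\nu_x-\frac1\beta\int_\Omega w\,d\nu_y\geq\frac25\,\frac{G(x,y)}\beta\,.
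\end{align}
Hence $G(x,y)\leq C\,G(p,y)$.

{\emph{The lower bound.}} We show first that $v$ is not small on all of $\Sigma$. By \eqref{e:close} and \eqref{e:sep}, Green's identity for $u$ and $v$, and then \eqref{e:gu} and \eqref{e:gv}, we have
\begin{align}
 \pi\leq\frac{4\pi}\beta\int_{M\setminus\Omega}u\,d\nu_y=\int_\Sigma\left(u\,\partial_\nn v-v\,\partial_\nn u\right)\leq C\int_\Sigma v^{1/2}\,\phi^6\,q\,.
\end{align}
Split the last integral according to whether $v\leq t$ or $v>t$, and use $v^{1/2}\leq\phi^4$ on the second part. By (A) and H\"older's inequality,
\begin{align}
 \pi\leq C\,t^{1/2}+C\,\operatorname{Area}\left(\Sigma\cap\{v>t\}\right)^{1/4}\,.
\end{align}
Taking $t$ small shows that (B) applies for some $\tau=\tau(\Lambda)>0$, so $\int_\Sigma f^4\leq C$. Since $f$ is subharmonic, Green's identity for $f$ and $w$ gives
\begin{align}
 4\pi\int_\Omega f\,d\nu_x\leq\int_\Sigma\left(w\,\partial_\nn f-f\,\partial_\nn w\right)\leq C\int_\Sigma(1+f)\,\phi^9\,q\leq C\,.
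\end{align}
By \eqref{e:sep}, we have $f\leq C$ at some point in the support of $\nu_x$. This means that $v\geq c>0$ at that point, and \eqref{e:close} gives $G(x,y)\geq c\,G(p,y)$.
\end{proof}

\subsection{The Harnack inequality and the Liouville theorem}

To pass to general harmonic functions, we write them as Green's potentials.

\begin{proof}[Proof of Theorem \ref{t:harnack}]
Let $C_1\geq2$ be the constant in Proposition \ref{p:green}. Choose regular values $r_1\in[C_1r,2C_1r]$ and $R\in[2C_1^2r_1,3C_1^2r_1]$, and let $G^R$ be the Dirichlet Green's function of $D_R$. If $x\in D_{r/C_1}$, then $G(x,\cdot)\leq C_1/R$ on $\partial D_R$. The maximum principle gives $0\leq G(x,\cdot)-G^R(x,\cdot)\leq C_1/R$. Using Proposition \ref{p:green} again,
\begin{align}\label{e:GR}
 \frac1{2C_1r_1}\leq G^R(x,y)\leq\frac{C_1}{r_1}\quad\text{for }x\in D_{r/C_1}\text{ and }b(y)=r_1\,.
\end{align}
Suppose that $h>0$ is harmonic on $D_{7C_1^3r}$. Let $\tilde h$ be the continuous function that equals $h$ on $D_{r_1}$, is harmonic on $\{r_1<b<R\}$ and vanishes on $\partial D_R$. Since $\tilde h\leq h$, it is superharmonic. Therefore $\tilde h=\int G^R(\cdot,y)\,d\omega(y)$ for a nonnegative measure $\omega$ on $\{b=r_1\}$. By \eqref{e:GR}, we get $\sup h\leq2C_1^2\inf h$ on $D_{r/C_1}$.
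\end{proof}

The second part of the next proof is the trace argument of P. Li, \cite{L}, applied to harmonic measure.

\begin{proof}[Proof of Corollary \ref{c:liouville}]
For (1), suppose that $h>0$ is harmonic and nonconstant. Apply Theorem \ref{t:harnack} to $h-\inf_Mh$ along a sequence $r_i\to\infty$ where $r_i^{-3}\Vol(D_{r_i})$ is bounded. The infima over $D_{r_i/C}$ tend to zero, so the suprema do too. This is a contradiction.

For (2), let $\omega_s$ be the harmonic measure of $D_s$ at $p$ and set $J_s(h_1,h_2)=\int h_1h_2\,d\omega_s$. By unique continuation, $J_s$ is an inner product on the entire harmonic functions. Theorem \ref{t:harnack} gives $N=N(\Lambda)>1$ so that, for large $s$, the harmonic measure of $D_{Ns}$ at any $x\in\overline{D_s}$ is at most $N\,\omega_{Ns}$. Thus $h(x)^2\leq N\,J_{Ns}(h,h)$ for every harmonic $h$.

Fix an $n$-dimensional space of harmonic functions that are $O(b^d)$. If $h_1,\dots,h_n$ is a $J_{Ns}$-orthonormal basis, then the last inequality gives $\sum h_i^2\leq N$ on $\overline{D_s}$. So the trace of $J_s$ with respect to $J_{Ns}$ is at most $N$ and, in any fixed basis,
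\begin{align}
 \det J_{Ns}\geq(n/N)^n\,\det J_s\,.
\end{align}
On the other hand, $\det J_{N^js}=O(N^{2dnj})$ as $j\to\infty$. Iterating the lower bound, we conclude that $n\leq N^{2d+1}$.
\end{proof}

\subsection{Manifolds with a Sobolev inequality}

Once the Harnack inequality holds at all points and scales, the heat kernel can be estimated by a known argument; cf. \cite{GT}.

\begin{proof}[Proof of Theorem \ref{t:sobolev}]
The volume bounds in (1) are \eqref{e:lowervol} and \eqref{e:uppervol}. In particular, Proposition \ref{p:green} and Theorem \ref{t:harnack} apply for every $p$ and $r$ with a uniform constant $C$. If $b(x,z)\leq b(x,y)/C^2$, then Proposition \ref{p:green} with pole $x$ and $r=b(x,y)/C$ gives $b(z,y)\geq b(x,y)/C$. This completes (1). Claim (2) follows by applying Theorem \ref{t:harnack} to $h-\inf h$ and $\sup h-h$ and iterating.

The Sobolev inequality gives $H\leq C\,t^{-3/2}$; see \cite{SC}. Let $H^r\leq H$ be the Dirichlet heat kernel of $D_r=D_r(p)$. By the spectral theorem, $|\partial_tH^r|\leq C\,t^{-5/2}$. Set
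\begin{align}
 m(t)=\int_{D_r}H^r(p,y,t)\,dy\quad\text{and}\quad E(x)=\frac1{4\pi}\int_{D_r}G^r(x,y)\,dy\,.
\end{align}
The upper volume bounds at $p$ and at $x$ give
\begin{align}\label{e:torsion}
 4\pi\,E(x)\leq\int_0^\infty\min\{C\,r^3,C\,s^{-3}\}\,ds\leq C\,r^2\,.
\end{align}
Since $G^r(p,\cdot)=u-1/r$, the lower volume bound for $D_{r/2}$ gives $E(p)\geq c\,r^2$. The semigroup property gives $E(p)\leq t+m(t)\sup E$. Hence there is a $c_1>0$ so that $m(T/2)\geq c$ for $T=c_1r^2$. It follows that
\begin{align}\label{e:diag}
 H^r(p,p,T)=\int_{D_r}H^r(p,y,T/2)^2\,dy\geq\frac{m(T/2)^2}{\Vol(D_r)}\geq c\,r^{-3}\,.
\end{align}

Fix $x$ and a small $\epsilon>0$. On $D_{\epsilon r}$, write $H^r(x,\cdot,T)$ as a harmonic function plus a function that vanishes on the boundary. The first is at most $C\,r^{-3}$ and, by \eqref{e:torsion}, the second is at most $C\,(\epsilon r)^2\,r^{-5}$ in absolute value. By (2), where we can assume $\alpha\leq1$, the oscillation of $H^r(x,\cdot,T)$ on $D_{\epsilon^2r}$ is at most $C\,\epsilon^\alpha\,r^{-3}$. Use this in each variable and choose $\epsilon$ small. Then \eqref{e:diag} gives
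\begin{align}\label{e:near}
 H^r(x,y,T)\geq c\,r^{-3}\quad\text{for all }x,y\in D_{\epsilon^2r}\,.
\end{align}
This proves (4). For (3), we can assume that $r$ is a regular value. The Neumann heat kernel $H^N$ of $D_r$ is at least $H^r$, and
\begin{align}
 \int_{D_r}\int_{D_r}H^N(x,y,T)\,|F(x)-F(y)|^2\,dx\,dy\leq2T\int_{D_r}|\nabla F|^2\,.
\end{align}
Combining this with \eqref{e:near} and the lower volume bound gives (3).
\end{proof}

\section{Failure of the Liouville theorem under collapse}

In this section, we prove Theorem \ref{t:example}. Let $(\rho,\theta,z)$ be cylindrical coordinates on $\RR^3$. Here $\nabla$ and $\Delta$ are Euclidean and $\Delta_2=\partial_\rho^2+\partial_z^2$. We use metrics in the form of Brill, \cite{B},
\begin{align}\label{e:brill}
 g_Z=\e^{2k}\left(\e^{2Z}\,(d\rho^2+dz^2)+\rho^2\,d\theta^2\right),
\end{align}
where $k$ and $Z$ do not depend on $\theta$. The scalar curvature, and the Laplacian of a function $h$ that does not depend on $\theta$, are
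\begin{align}
 S_Z&=2\,\e^{-2k-2Z}\left(-\Delta_2Z-2\,\Delta k-|\nabla k|^2\right),\label{e:SZ}\\
 \Delta_{g_Z}h&=\e^{-2k-2Z}\,\cL h\,,\quad\text{where }\cL=\Delta+\langle\nabla k,\nabla\,\cdot\,\rangle\,.
\end{align}
The point is that $\cL$ does not involve $Z$. We will choose $k$ so that the plane $z=0$ acts as an insulating wall, and then choose $Z$ to make the scalar curvature nonnegative. Given a large constant $K_0$, set
\begin{align}
 \sigma=\sqrt{1+|x|^2}\,,\qquad N=24\log(K_0+\log\sigma)\,,\qquad k=N\,\frac{1+z^2}{\sigma^2}=N-N\,\frac{\rho^2}{\sigma^2}\,.
\end{align}

\begin{Lem}\label{l:Z}
There are constants $K_0$ and $A$ so that $Z=A\,N^2\rho/\sigma$ satisfies $-\Delta_2Z\geq2\,\Delta k+|\nabla k|^2$ for $\rho>0$.
\end{Lem}

\begin{proof}
We have $\sigma\,|\nabla N|+\sigma^2\,|\nabla^2N|\leq C/K_0$. Moreover, $\Delta(\rho^2/\sigma^2)=4\,\sigma^{-2}+O(\rho^2\sigma^{-4})$ and $|\nabla(\rho^2/\sigma^2)|\leq C\rho\,\sigma^{-2}$. For large $K_0$, the term $-4N\sigma^{-2}$ in $\Delta k$ absorbs the terms containing derivatives of $N$, so
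\begin{align}
 2\,\Delta k+|\nabla k|^2\leq C\,N^2\rho^2\sigma^{-4}\leq C\,N^2\rho\,\sigma^{-3}\,.
\end{align}
On the other hand, $-\Delta_2(\rho/\sigma)=\rho\,(4+|x|^2)\,\sigma^{-5}\geq\rho\,\sigma^{-3}$. The terms in $\Delta_2(N^2\rho/\sigma)$ containing derivatives of $N$ are at most $CK_0^{-1}N\rho\,\sigma^{-3}$. Thus $-\Delta_2Z\geq\frac A2\,N^2\rho\,\sigma^{-3}$ for large $K_0$, and we can take $A=2C$.
\end{proof}

The next lemma gives the barriers.

\begin{Lem}\label{l:barrier}
If $0<a<1$, then $\cL\,|x|^{-a}\leq0$ and $\cL\left(\e^{-k/2}+1/\log|x|\right)\leq0$ for large $|x|$.
\end{Lem}

\begin{proof}
Since $\langle x,\nabla k\rangle\to0$ at infinity, on radial functions we have $|x|^2\cL=\partial_t^2+(1+o(1))\,\partial_t$, where $t=\log|x|$. This gives the first claim and shows that $|x|^2\cL(1/t)=-(1+o(1))\,t^{-2}$. Next,
\begin{align}
 \cL\,\e^{-k/2}\leq-\tfrac12\,\e^{-k/2}\,\Delta k\quad\text{and}\quad|x|^2\,\Delta k=N\left(2-6\,z^2/|x|^2\right)+o(1)\,.
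\end{align}
Where $|z|\leq|x|/2$, we get $\cL\,\e^{-k/2}\leq0$. Elsewhere $k\geq N/4$, so $|x|^2\cL\,\e^{-k/2}\leq3N\e^{-N/8}=o(t^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
The metric $g_Z$ is only Lipschitz along the axis. We will cut $Z$ off there and correct the scalar curvature by a small conformal change.

By Lemma \ref{l:barrier}, the operator $\cL$ has a positive Green's function that is $O(|x|^{-a})$ for every $a<1$. Let $\eta_0$ be the potential of a nonnegative radial bump function, normalized so that $0<\eta_0\leq1$. Let $\{\chi_j(z)\}_{j\in{\bf Z}}$ be a partition of unity with $\chi_j$ supported in $|z-j|<1$. Fix a cutoff function $0\leq\chi\leq1$ that is one on $[0,1/2]$ and zero on $[1,\infty)$. For $\epsilon_j\in(0,1)$ to be chosen, set
\begin{align}
 Z_1=Z-\sum_jZ\,\chi_j(z)\,\chi(\rho/\epsilon_j)\,.
\end{align}
Then $0\leq Z_1\leq Z$ and $Z_1$ vanishes near the axis, so $g_{Z_1}$ is smooth.

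The function $Z$ is smooth on the closed half-plane and vanishes on its boundary. Hence $\Delta_2$ of the $j$-th term in the sum is bounded by $C_j/\epsilon_j$ and supported in $\{\rho\leq\epsilon_j,\,|z-j|\leq1\}$, where $C_j$ does not depend on $\epsilon_j$. Dominate its absolute value by a smooth axisymmetric $V_j\leq2C_j/\epsilon_j$ that is supported in $\{\rho\leq2\epsilon_j,\,|z-j|\leq2\}$. The $L^{7/4}$ norm of $V_j$ tends to zero with $\epsilon_j$. By local elliptic estimates and the maximum principle, so does the supremum of the $\cL$-potential of $V_j$ divided by $\eta_0$. We can therefore choose the $\epsilon_j$ so that the potential $\eta$ of $V=\sum V_j$ satisfies
\begin{align}
 \cL\eta=-V\quad\text{and}\quad0\leq\eta\leq\eta_0\,.
\end{align}
Set $\psi=1+\eta\in[1,2]$ and $g=\psi^4\,g_{Z_1}$. This metric is at least the Euclidean one, so it is complete. By \eqref{e:SZ} and Lemma \ref{l:Z}, its scalar curvature satisfies
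\begin{align}
 \e^{2k+2Z_1}\,\psi^5\,S\geq-2\,V\psi+8\,V\geq0\,.
\end{align}

If $B$ is axisymmetric with $\cL B\leq0$ and $B\leq3$, then
\begin{align}
 \psi\,\cL(B+3\eta)-(B+3\eta)\,\cL\psi\leq V\,(B-3)\leq0\,.
\end{align}
This says that $(B+3\eta)/\psi$ is superharmonic for $g$. Taking $B=\eta_0$, we see that $g$ has a Green's function that is $O(|x|^{-a})$ for every $a<1$. The volume density of $g$ is at most $2^6\,\e^{3N+2AN^2}$, which is $|x|^{o(1)}$ at infinity. Together, these give $\Vol(D_r)=O(r^{3+\epsilon})$ for every $\epsilon>0$.

Finally, fix a large $r_0$ and take
\begin{align}
 B=\e^{-k/2}+1/\log|x|+(r_0/|x|)^{1/2}\quad\text{on }|x|\geq r_0\,.
\end{align}
By Lemma \ref{l:barrier}, the function $B_1=(B+3\eta)/\psi$ is superharmonic for $g$ there. It is greater than $1/4$ on $|x|=r_0$ and on $z=0$, and it tends to zero along both ends of the axis. Let $s_\pm$ be $(1/4-B_1)_+$ on $\{|x|>r_0,\,\pm z>0\}$ and zero elsewhere. These functions are subharmonic and $s_+\leq1/4-s_-$. Perron's method gives a harmonic function $h$ with
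\begin{align}
 0\leq s_+\leq h\leq1/4-s_-\leq1/4\,.
\end{align}
It tends to $1/4$ along one end of the axis and to zero along the other.
\end{proof}

\appendix

\section{Green's functions and parallel curves}\label{s:app}

We collect here the standard facts that were used above.

The sets $D_r$ are connected and precompact, and $\int_{b=s}|\nabla u|=4\pi$ at each regular value $s$. The function $\min\{u,1/s\}$ is the Green's potential of the probability measure $|\nabla u|\,dA/(4\pi)$ on $\{b=s\}$. This measure is the harmonic measure of $D_s$ at $p$. Hence, for every $x$ and every superharmonic $v$,
\begin{align}\label{e:mean}
 \frac1{4\pi}\int_{b=s}G(x,\cdot)\,|\nabla u|\leq\frac1s\quad\text{and}\quad\frac1{4\pi}\int_{b=s}v\,|\nabla u|\leq v(p)\,.
\end{align}

Suppose that the Sobolev inequality in Theorem \ref{t:sobolev} holds. Then the Dirichlet Green's functions $u_j$ of an exhaustion converge to a positive Green's function $u$. The function $\min\{u_j,1/r\}$ has energy $4\pi/r$. Using it in the Sobolev inequality and taking the limit gives
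\begin{align}\label{e:uppervol}
 \Vol(D_r)\leq(4\pi\,C_S)^3\,r^3\,.
\end{align}
It also gives $\min\{u,1\}\in L^6$. The mean value inequality on unit balls, which needs only the Sobolev inequality (see \cite{SC}), then shows that $u\to0$ at infinity.

Finally, we recall the inequality of Fiala and Hartman, \cite{H}; see also chapter $4$ of \cite{SST}. Let $E$ be a smooth compact Riemannian surface whose boundary is a single curve of length $L$ and total geodesic curvature $\kappa$. Let $d$ be the distance to the boundary and $T_s=\{d\leq s\}$. For almost every $s\in(0,\max d)$, the set $T_s$ is a surface with piecewise smooth boundary. The length $\ell(s)$ of $\{d=s\}$ agrees almost everywhere with a function of bounded variation, $\ell(0+)=L$, and
\begin{align}\label{e:hartman}
 \ell'(s)\leq2\pi\,\chi(T_s)-\kappa-\int_{T_s}K
\end{align}
in the sense of measures.

\end{document}
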